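\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcounter{claim}
\newenvironment{proof}
  {\par\noindent\setcounter{claim}{0}{\sc proof ---}}
  {\hfill$\Box$\par\vspace{2ex}}
\newenvironment{claim}
  {\par\refstepcounter{claim}\vspace{1ex}\noindent(\arabic{claim})\itshape}
  {\par\vspace{1ex}}
\newenvironment{proofclaim}
  {\par\noindent\ignorespaces}
  {\unskip\ Claim~(\arabic{claim}) follows.\par\vspace{1ex}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\cost}{cost}

\title{The $k$-in-a-tree problem in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  For every fixed $k$, we show how to decide in time $n^{O(\log^4 n)}$
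  whether $k$ given vertices of an arbitrary graph on $n$ vertices lie
  in an induced tree.  In triangle-free graphs, we find such a tree of
  minimum weight in polynomial time.
\end{abstract}

\section{Introduction}

An instance of \emph{$k$-in-a-tree} is a graph with $k$ prescribed
vertices, called the \emph{terminals}.  The question is whether some
induced tree contains them all.  The first non-trivial case is $k=3$,
and its solution has become a standard tool for detecting induced
subgraphs.

\begin{theorem}[Chudnovsky and Seymour \cite{CS}]
  \label{th:three}
  Three-in-a-tree can be solved, and a tree found when there is one,
  in polynomial time.
\end{theorem}

More terminals can be handled when short cycles are excluded.  The
following is the algorithmic content of the main theorem of
Section~3.4 in Trotignon's habilitation~\cite{HDR}.

\begin{theorem}[Derhy, Picouleau and Trotignon \cite{DPT}, Liu and
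  Trotignon \cite{LT}]
  \label{th:girth}
  For $k\geq 4$, the $k$-in-a-tree problem can be solved in time
  $O(n^4)$ in graphs of girth at least $k$.
\end{theorem}

Trotignon~\cite{HDR} asks for a polynomial algorithm in graphs of
girth at least~7, and Liu and Trotignon~\cite{LT} ask the same for
girth at least~5.  For fixed $k$, polynomial algorithms are known in
several other classes, among them claw-free graphs~\cite{FKLP} and
(theta, wheel)-free graphs~\cite{RTV}.  When $k$ is part of the input
the problem is NP-complete, even in bipartite graphs~\cite{DP}, and it
is W[1]-hard with parameter $k$~\cite{GSSS}.

In general graphs, Lai, Lu and Thorup~\cite{LLT} solve three-in-a-tree
in near linear time, and point out that the complexity is unknown for
each fixed $k\geq 4$.  We are not aware of any subexponential
algorithm, even for $k=4$.  NP-completeness was a real possibility,
since it holds for finding a hole through two vertices~\cite{B}, and
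for finding an induced tree through four vertices with at most one
vertex of degree greater than two~\cite{DPT}.

We remove the assumption on the girth, in two ways.  Let $k$ be fixed.

\begin{itemize}
\item In \emph{all} graphs, $k$-in-a-tree can be solved
  deterministically in time $n^{O(\log^4 n)}$
  (Theorem~\ref{th:main}).  Hence it is not NP-complete for any fixed
  $k$, unless every problem in NP has a quasi-polynomial algorithm.
\item In triangle-free graphs, $k$-in-a-tree can be solved in
  polynomial time, even in its minimum weight version
  (Theorem~\ref{th:trianglefree}).  For fixed $k$, this answers the
  two questions above.
\end{itemize}

We do not reach polynomial time in general graphs.  Also, our
exponents depend on $k$, unlike the one in Theorem~\ref{th:girth}.
The hardness results above show that this is to be expected.

\subsection*{Outline}

Section~\ref{sec:insert} shows how to insert a vertex into a tree.
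This is already enough for triangle-free graphs, which are treated in
Section~\ref{sec:trianglefree}.

The general algorithm rests on Section~\ref{sec:join}.  There we prove
that two trees, each with a pending path, can be rebuilt into a single
tree, unless the two paths are separated by the neighborhoods of
$O(\log n)$ vertices.  So it is enough to find a forest with
sufficiently many pending paths that are hard to separate from the
bulk of the graph.  Such forests, called drafts, are studied in
Section~\ref{sec:draft}.

To find a draft we use recursion.  It uncovers the part of a tree that
is near the terminals (Section~\ref{sec:uncover}), but gives no
control on where the tree branches.  Section~\ref{sec:tripod} gets
around this: either we find subdivided claws that supply all the
branching we need, or we learn where branching can take place.  The
pieces are assembled in Section~\ref{sec:main}.

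\subsection*{Conventions}

Graphs are finite and simple.  A path, tree or forest \emph{of $G$} is
always induced, and we identify induced subgraphs with their vertex
sets.  For a set $S$ of vertices, $N[S]$ consists of $S$ and the
vertices with a neighbor in $S$, and $N(S)=N[S]\sm S$.  Two sets are
\emph{anticomplete} if they are disjoint and no edge joins them.  The
path from $u$ to $v$ in a tree $T$ is $uTv$.

An integer $k\geq 3$ is fixed throughout, and the constants in
$O(\cdot)$ may depend on it.  The set of terminals is $Z$, with $1\leq
|Z|\leq k$.  A \emph{solution} is a tree of the graph that contains
$Z$.  It is \emph{minimal} if all its leaves are terminals.  The
\emph{nodes} of a forest are its terminals and its vertices of degree
at least~3.  Its \emph{segments} are the paths that remain when the
nodes are deleted.  A minimal solution has at most $k$ leaves, maximum
degree at most $k$, at most $2k$ nodes and at most $2k$ segments.  To
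\emph{guess} an object means to try all possibilities for it.

\section{Inserting a vertex into a tree}
\label{sec:insert}

The first two lemmas are variations on the lemma used in~\cite{LT} to
link a new terminal to a tree.  Let $T$ be a tree of a graph and $v$ a
vertex outside $T$.  A family $\cal Q$ of disjoint paths of $T$ is
\emph{suitable for $v$} if:
\begin{itemize}
\item all vertices of these paths have degree at most~2 in $T$;
\item when $v$ has a unique neighbor in a path $Q\in\cal Q$, this
  neighbor is not an end of $Q$.
\end{itemize}

Suppose that such a family avoids a vertex $r$ of $T$ and covers all
neighbors of $v$ in $T\sm r$.  Root $T$ at $r$.  The vertex of a path
$Q\in\cal Q$ that is closest to $r$ has its parent outside $Q$, so it
is an end of $Q$.  We may therefore orient $Q$ away from $r$.  For
each $Q$ that contains a neighbor of $v$, let $e$ and $f$ be the first
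and last such neighbors.  Delete the subpath of $Q$ that starts at the
predecessor of $e$ (at $e$, if $e$ is the first vertex of $Q$) and
stops at the predecessor of $f$.  We denote by $\cut(T,r)$ what
remains of $T$.

\begin{lemma}
  \label{l:cut}
  If $v$ is adjacent to $r$, then $\cut(T,r)\cup\{v\}$ is a tree.
  Otherwise it is a forest with two components, one containing $r$ and
  the other containing $v$.  In both cases, every neighbor of $v$ in
  $\cut(T,r)\sm r$ has lost its parent.
\end{lemma}

\begin{proof}
  As $\cal Q$ is suitable, $f$ is not the first vertex of $Q$.  So the
  deleted subpath is non-empty, and $f$ is the only vertex outside it
  whose parent is in it.  Hence the components of $\cut(T,r)$ are
  rooted at $r$ and at the vertices $f$.  Apart possibly from $r$,
  these vertices $f$ are exactly the remaining neighbors of $v$.
\end{proof}

\begin{lemma}
  \label{l:insert}
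  Let $\cal Q$ be suitable for $v$ and cover all neighbors of $v$ in
  $T$.  Suppose that on some $Q\in\cal Q$, the first and last
  neighbors $e$ and $f$ of $v$ are equal or non-adjacent.  Then $T\cup
  \{v\}$ contains a tree that includes $v$ and all vertices of $T$ not
  covered by $\cal Q$, and that avoids the interior of $eQf$.
\end{lemma}

\begin{proof}
  If $e=f$, apply Lemma~\ref{l:cut} with $r=e$ and the family ${\cal
    Q}\sm\{Q\}$.  Otherwise, deleting the interior of $eQf$ leaves two
  trees.  Apply Lemma~\ref{l:cut} to both, with roots $e$ and $f$.
\end{proof}

The next lemma is a simple case of the cleaning method,
see~\cite{CCLSV,HDR}.  A minimal solution $T$ is \emph{clean} if no
vertex outside $T$ is adjacent to a node of $T$ or to a neighbor in
$T$ of a node.  Then for every $v\notin T$, the segments of $T$ are
suitable for $v$ and cover its neighbors in $T$.  A minimal solution
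$T$ is \emph{light} if $|T\cap N[v]|\leq 6k$ for every vertex $v$ of
the graph.

\begin{lemma}
  \label{l:clean}
  In polynomial time, one can list induced subgraphs of $G$ containing
  $Z$, so that every minimal solution of $G$ is a clean solution of
  one of them.  Moreover, a clean solution with the minimum number of
  vertices among all solutions is light.
\end{lemma}

\begin{proof}
  List the graphs $G\sm (N(R)\sm R')$ for all $Z\subseteq R\subseteq
  R'$ with $|R'|\leq 10k$.  For a minimal solution $T$, take for $R$
  and $R'$ the sets of vertices within distance 1 and 2 of a node in
  $T$.

  Now let $T$ be clean and of minimum size.  If $v\in T$, then $|T\cap
  N[v]|\leq k+1$.  If $v\notin T$, then $v$ has at most three
  neighbors in each segment, since otherwise Lemma~\ref{l:insert}
  gives a smaller solution.
\end{proof}

\section{Triangle-free graphs}
\label{sec:trianglefree}

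In a triangle-free graph, the condition on $e$ and $f$ in
Lemma~\ref{l:insert} always holds.  This leads to a shortest path
detector, a method that goes back to~\cite{CCLSV}.

\begin{theorem}
  \label{th:trianglefree}
  Let $k$ be fixed.  Given a triangle-free graph with positive integer
  weights on its vertices and at most $k$ terminals, one can find in
  polynomial time a solution of minimum weight, or report that there
  is no solution.
\end{theorem}

\begin{proof}
  Replace the weight $w$ of the $i$-th vertex by $2^nw+2^{i-1}$.  Now
  distinct sets have distinct weights, and an optimal solution is also
  optimal for the original weights.  Let $T$ be the optimal solution.
  It is minimal, and by trying all graphs from Lemma~\ref{l:clean} we
  may assume that it is clean in $G$.

  \begin{claim}
    Every segment $Q$ of $T$ has minimum weight among the paths of $G$
    with the same ends.
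  \end{claim}

  \begin{proofclaim}
    Suppose that $Q'$ has the same ends and smaller weight.  Then $Q$
    has interior vertices, and deleting them from $T$ leaves two
    anticomplete trees $T_1$ and $T_2$.  The interior of $Q'$ contains
    a path $S$ from $v_1$ to $v_2$, disjoint from $T_1\cup T_2$, such
    that $v_i$ has a neighbor in $T_i$ for $i=1,2$.  Take $S$ minimal,
    so that no vertex of $S\sm v_i$ has a neighbor in $T_i$.

    There is a tree $T'_i\subseteq T_i\cup\{v_i\}$ that contains $v_i$
    and the terminals of $T_i$.  Indeed, if $v_i\in Q$, then $v_i$ has
    a single neighbor in $T_i$.  Otherwise $v_i\notin T$, and
    Lemma~\ref{l:insert} applies to the segments of $T$ that lie in
    $T_i$.  Now $T'_1\cup S\cup T'_2$ is a solution of smaller weight
    than $T$, a contradiction.
  \end{proofclaim}

  The algorithm guesses the nodes of $T$ and the two ends of each
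  segment.  It joins each pair of ends by a path of minimum weight,
  and tests whether these paths and the nodes induce a solution.  It
  returns the best solution found.
\end{proof}

\section{Joining two trees}
\label{sec:join}

From now on triangles are allowed.  A vertex may then be adjacent to
just two consecutive vertices of each segment that it sees.  Inserting
it cuts these segments, and leaves new loose ends from which we may
try again.  We explore all that can be reached in this way, much as in
P\'osa's rotations~\cite{P} and in the hopping argument of H\"aggkvist
and Thomassen~\cite{HT}.  The difficulty is that a vertex inserted
early may block one that we need later.  We prevent this with a random
coloring, in the spirit of random separation~\cite{CCC}.

A \emph{tail} of a forest $F$ is a path of $F\sm Z$ in which one end,
the \emph{tip}, has degree~1 in $F$ and all other vertices have
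degree~2 in $F$.

\begin{theorem}
  \label{th:join}
  There is a constant $\gamma=\gamma(k)$ with the following property.
  Let $H$ be a graph on at most $n$ vertices.  Let $F$ be a forest of
  $H$ that contains $Z$ and has two components, and let $A$ and $B$ be
  tails of $F$ in different components.  Suppose that for every set
  $X$ of at most $\gamma\log n$ vertices, some component of $H\sm
  N[X]$ meets both $N[A]$ and $N[B]$.  Then $H$ contains a solution.
\end{theorem}

\begin{proof}
  Suppose that $H$ has no solution.  Then each component of $F$
  contains a terminal.  By deleting leaves, we may assume that every
  leaf of $F$ is a terminal or the tip of $A$ or $B$.  By extending
  $A$ and $B$, we may assume that they are segments.  Let $P_1,\dots,
  P_m$ be the other segments, so $m\leq 2k$, and let $P$ be their
  union.  In this proof, nodes and distances always refer to $F$.

  A vertex of $H\sm F$ is \emph{free} if it has no neighbor within
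  distance~2 of a node.  A \emph{core} is a set $I=I_1\cup\dots\cup
  I_m$, where $I_j$ is a possibly empty subpath of $P_j$ at distance
  at least~3 from all nodes.  We write $I^+$ for the set of vertices
  within distance~2 of $I$, so $I^+\subseteq P$.

  The \emph{extremes} of a free vertex are its first and last
  neighbors on each $P_j$.  Its \emph{$I$-marks} are its first and
  last neighbors on each $I_j$ and on each component of $P\sm I$.
  There are at most $6m$ of them, and they include the extremes.  When
  the vertices of $P$ are colored red and blue, a free vertex
  \emph{fits} $I$ if:
  \begin{itemize}
  \item it has no neighbor within distance~3 of an end of some $I_j$;
  \item its $I$-marks outside $I$ are blue;
  \item all vertices within distance~3 of its $I$-marks in $I$ are red.
  \end{itemize}

  \begin{claim}
    \label{c:color}
    The vertices of $P$ can be colored so that for every core $I$,
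    there is a path $L$ whose vertices all fit $I$, whose first vertex
    has a neighbor in $A\cup (P\sm I)$, and whose last vertex has a
    neighbor in $B\cup I$.
  \end{claim}

  \begin{proofclaim}
    Fix a core $I$, and put $S=A\cup(P\sm I)$, $S'=B\cup I$ and
    $s=\lceil 2^{84m}(2m+1)\ln n\rceil$.  Let $X_1$ be the set of
    vertices within distance~3 of a node or of an end of some $I_j$.
    For $i=1,\dots,s$, let $L_i$ be a shortest path of $H\sm N[X_i]$
    from $N[S]$ to $N[S']$.

    The path $L_i$ contains no node, and it also avoids $S\cup S'$.
    Indeed, it has only one vertex in $N[S]$ and only one in $N[S']$.
    So if it meets $S\cup S'$, it is a single vertex, incident with an
    edge between $S$ and $S'$.  But such an edge contains an end of
    some $I_j$, and this end is in $X_1$.  Hence the vertices of $L_i$
    are free and satisfy the first condition for fitting $I$.  Its
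    interior vertices have no neighbor in $F$.  Let $X_{i+1}$ consist
    of $X_i$ and the vertices within distance~6 of an $I$-mark of an
    end of $L_i$.  Since $F$ has at most $k+2$ leaves, $|X_i|=O(i)$.
    So if $\gamma$ is large enough, all the paths $L_1,\dots,L_s$
    exist.

    For the vertices of $L_i$ to fit $I$, certain vertices of $P\sm I$
    must be blue and certain vertices of $I$ must be red, at most
    $84m$ in total.  These sets of vertices are disjoint for distinct
    $i$.  So in a uniformly random coloring, all $s$ paths fail with
    probability at most $(1-2^{-84m})^s\leq n^{-2m-1}$.  As there are
    at most $n^{2m}$ cores, some coloring works for all of them.
  \end{proofclaim}

  Fix such a coloring.  A \emph{state} is a pair $(F',z)$, where $F'$
  is a forest of $H$ that contains $B$, the vertex $z$ and all the
  nodes, and where:
  \begin{itemize}
  \item every component of $F'$ contains $z$ or $B$;
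  \item every vertex of $F'\cap P$ has degree at most~2 in $F'$, and
    if $z\in P$, then $z$ has degree at most~1 in $F'$.
  \end{itemize}
  As there is no solution, $F'$ has two components: $F'_z$, which
  contains $z$, and $F'_B$, which contains $B$.  The \emph{threads} of
  the state are the components of $(F'\cap P)\sm z$.  Each is a
  subpath of some $P_j$.  A vertex $v\notin F'$ is \emph{ready} for
  $(F',z)$ if:
  \begin{itemize}
  \item $v$ is adjacent to $z$, and its other neighbors in $F'$ are in
    $P\cup B$;
  \item whenever $v$ is adjacent to an end of a thread, this end is
    red and $v$ has another neighbor in the thread.
  \end{itemize}
  In that case, the threads of each component of $F'$ are suitable
  for $v$.

  Let $I$ be a core and $W$ a set of free vertices.  A
  \emph{candidate} for $(I,W)$ is a free vertex outside $W$ that has a
  neighbor in $A\cup W\cup(P\sm I)$, and whose extremes outside $I$
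  are all blue.  The pair $(I,W)$ is \emph{good} if $W$ is
  anticomplete to $B\cup I$, and every candidate is ready for some
  state $(F',z)$ such that
  \[
  I^+\subseteq F'\sm z \quad\text{and}\quad F'\subseteq F\cup W.
  \tag{$*$}
  \]

  The largest core forms a good pair with $W=\emptyset$.  Indeed, a
  candidate for this pair is free, so it must have a neighbor in $A$.
  Take for $z$ its neighbor in $A$ farthest from the tip, and obtain
  $F'$ from $F$ by shortening $A$ so that $z$ becomes its tip.

  Choose a good pair $(I,W)$ with $|W|$ maximum, and let $L$ be given
  by~(\ref{c:color}).  The last vertex of $L$ is not in $W$.  Let $v$
  be the first vertex of $L$ that is not in $W$.  It fits $I$ and is a
  candidate, so it is ready for a state $(F',z)$ satisfying $(*)$.
  Note that each non-empty $I_j$ lies in a single thread, together
  with the two vertices of $P_j$ on each side of it.

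  \begin{claim}
    \label{c:noB}
    The vertex $v$ has no neighbor in $B$, and does not have two
    non-adjacent neighbors in a thread of $F'_B$.
  \end{claim}

  \begin{proofclaim}
    By Lemma~\ref{l:cut}, $\cut(F'_z,z)\cup\{v\}$ is a tree that
    contains the terminals of $F'_z$.  So no tree of $F'_B\cup\{v\}$
    contains $v$ and the terminals of $F'_B$.  If $v$ has a neighbor
    in $B$, let $b$ be the one farthest from the tip.  Since $W$ is
    anticomplete to $B$, the path $B$ is a tail of $F'$.  Shorten it
    so that $b$ is its tip.  Then Lemma~\ref{l:cut} with root $b$
    gives such a tree.  If $v$ has no neighbor in $B$ but has two
    non-adjacent neighbors in a thread of $F'_B$, then
    Lemma~\ref{l:insert} gives one.
  \end{proofclaim}

  Orient the threads of $F'_z$ away from $z$, and those of $F'_B$
  towards $B$.  A thread $Q$ is \emph{touched} if it contains a
  neighbor of $v$.  We then denote the first and last such neighbors
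  by $e_Q$ and $f_Q$.  Obtain $I'$ from $I$ by removing, for every
  touched thread $Q$, the vertices of $Q$ that precede $f_Q$ or are
  within distance~3 of $f_Q$.  Put $W'=W\cup\{v\}$.  Then $I'$ is a
  core and $W'$ is anticomplete to $B\cup I'$.  We shall prove that
  $(I',W')$ is good, which contradicts the choice of $W$.

  \begin{claim}
    \label{c:red}
    If $Q$ is touched and $w\in Q\cap I$ is within distance~3 of $e_Q$
    or $f_Q$, then $w$ is red and $w\notin I'$.
  \end{claim}

  \begin{proofclaim}
    By definition $w\notin I'$.  Say $w\in I_j$, and let $x\in\{e_Q,
    f_Q\}$ be within distance~3 of $w$.  As $v$ fits $I$, no end of
    $I_j$ is within distance~3 of $x$, so $x\in I_j$.  Since
    $I_j\subseteq Q$, the vertex $x$ is an $I$-mark of $v$.  Hence $w$
    is red.
  \end{proofclaim}

  Let $v'$ be a candidate for $(I',W')$.  If it is a candidate for
  $(I,W)$, the state that it already has will do.  So suppose it is
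  not.  Its extremes outside $I$ are outside $I'$, hence blue.  It
  follows that $v'$ has no neighbor in $A\cup W\cup(P\sm I)$.
  Together with~(\ref{c:red}), this gives:

  \begin{claim}
    \label{c:far}
    All neighbors of $v'$ in $F\cup W$ are in $B\cup I$.  No extreme
    of $v'$ lies on a touched thread $Q$ within distance~3 of $e_Q$ or
    $f_Q$.
  \end{claim}

  We now build a state $(F'',z')$ for $v'$.  Let $b$ be the tip of
  $B$, and put
  \[
  F_0=\cut(F'_z,z)\cup\cut(F'_B,b)\cup\{v\}.
  \]
  By Lemma~\ref{l:cut}, $F_0$ is a forest with two components.  One
  contains $B$, and the other contains $v$ and $\cut(F'_z,z)$.

  \medskip
  \noindent{\bf Case 1:} $v'$ is adjacent to $v$.  Put $F''=F_0$ and
  $z'=v$.
  \medskip

  In the other cases, $v'$ has a neighbor in $I\sm I'$, on some
  touched thread $Q$.  Let $y$ be the first neighbor of $v'$ on $Q$.
  Then $y\in I\sm I'$.  If $y\in I_j$, then all neighbors of $v'$ on
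  $P_j$ are in $I_j\subseteq Q$, so $y$ is an extreme of $v'$.
  By~(\ref{c:far}), $y$ is at distance at least~4 from $e_Q$ and
  $f_Q$, and so it precedes $f_Q$.  We put $z'=y$.

  \medskip
  \noindent{\bf Case 2:} $y$ precedes $e_Q$.  If $Q\subseteq F'_z$,
  start from $F_0$, in which $y$ is in the component of $v$.  If
  $Q\subseteq F'_B$, start instead from $\cut(F'_z,z)\cup\cut(F'_B,y)
  \cup\{v\}$, where in the suitable family $Q$ is replaced by its part
  after $y$.  This forest has two components, those of $y$ and of $v$.
  The path of $F'$ from $y$ to $B$ has lost the predecessor of $f_Q$,
  so $B$ is in the component of $v$.  In both situations, the
  remaining vertices of $Q$ strictly between $y$ and $f_Q$ form a path
  that hangs from $y$.  Delete them to obtain $F''$.

  \medskip
  \noindent{\bf Case 3:} $y$ lies between $e_Q$ and $f_Q$.
  By~(\ref{c:noB}), $Q\subseteq F'_z$.  Let $g$ be the last neighbor
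  of $v$ on $Q$ that equals or precedes $y$.  Then $g$ is not an end
  of $Q$.  This follows from $(*)$ if $g\in I$.  Otherwise $g$ is an
  $I$-mark of $v$ outside $I$, so it is blue, while an end of $Q$
  adjacent to $v$ must be red.  Therefore $gQy$, the predecessor of
  $g$ and the successor of $y$ are all missing from $F_0$.  So $gv$ is
  the only edge between $gQy$ and $F_0$.  Put $F''=F_0\cup gQy$.
  \medskip

  In all cases $F''$ is a forest that contains $B$ and the nodes, and
  each of its components contains $z'$ or $B$.  Every neighbor of $v$
  in $(F''\cap P)\sm z$ has lost one of its neighbors in $F'$.  In
  Cases~2 and~3, $y$ has degree~1 in $F''$.  So $(F'',z')$ is a state,
  and $F''\subseteq F\cup W'$.  Vertices were deleted only from
  touched threads $Q'$, and never beyond the successor of $f_{Q'}$.
  So $(I')^+\subseteq F''\sm z'$.

  It remains to see that $v'$ is ready for $(F'',z')$.  It is adjacent
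  to $z'$, and its other neighbors in $F''$ are in $B\cup I$.  Let $w$
  be a neighbor of $v'$ that is an end of a thread of $(F'',z')$.
  Then $w\in I_j$ for some $j$, and $w$ is an interior vertex of a
  thread $Q'$ of $(F',z)$.  This thread has been altered, so it is
  touched.  If we are in Case~2 or~3 and $Q'=Q$, then $w$ comes after
  $y$, and hence $w=f_Q$.  Otherwise $Q'$ has lost a single subpath,
  whose ends are within distance~1 of $\{e_{Q'},f_{Q'}\}$, and $w$ is
  next to this subpath.  Either way, $w$ is within distance~2 of
  $e_{Q'}$ or $f_{Q'}$, and its new thread contains all of $Q'$ on one
  side of $w$.

  By~(\ref{c:red}), $w$ is red.  By~(\ref{c:far}), $w$ is not an
  extreme of $v'$.  So $v'$ has neighbors on $P_j$ on both sides of
  $w$, and they lie in $I_j\subseteq Q'$.  One of them is in the new
  thread of $w$.  Thus $v'$ is ready, and $(I',W')$ is good.
\end{proof}

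\section{Drafts}
\label{sec:draft}

Let $G$ be a graph on $n\geq 2$ vertices.  For $X\subseteq V(G)$, let
$\beta(X)$ be the component of $G\sm N[X]$ with more than $n/2$
vertices, or the empty set if there is none.  Note that
$\beta(X')\subseteq\beta(X)$ when $X\subseteq X'$.  This is an
analogue of the havens of Seymour and Thomas~\cite{ST} for separators
that are dominated by few vertices.  Such separators are a familiar
tool in quasi-polynomial algorithms, see~\cite{GL}.

We say that $X$ \emph{hides} a set $S$ if $\beta(X)\cap N[S]=
\emptyset$.  The \emph{cost} of $S$ is the minimum size of a set that
hides $S$.  We use the following facts without reference:
\[
\cost(\{v\})\leq 1,\qquad
\cost(S)\leq\cost(S\cup S')\leq\cost(S)+\cost(S').
\]
In particular, a path of cost at least $a\geq 1$ has an initial
subpath of cost exactly $a$.  When $a=O(\log n)$, we can find a set of
size at most $a$ that hides $S$, or see that there is none, in time
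$n^{O(\log n)}$.  We put
\[
\lambda=\lceil\gamma\log n\rceil \quad\text{and}\quad c=9^k(\lambda+1).
\]

A \emph{draft} consists of a forest $F$ of $G$ that contains $Z$, and
of pairwise disjoint tails $A_1,B_1,\dots,A_r,B_r$ of $F$, where
$0\leq r\leq 2k$.  We require that $F$ becomes a tree when, for each
$i$, a new edge $e_i$ is added between the tips of $A_i$ and $B_i$.
It is an \emph{$a$-draft} if these $2r$ tails all have cost at least
$a$.  A solution is an $a$-draft for every $a$, with $r=0$.

\begin{theorem}
  \label{th:draft}
  Let $Y\subseteq V(G)$ and $a\geq 9^k(|Y|+\lambda+1)$.  If $F$ is the
  forest of an $a$-draft, then $G[F\cup\beta(Y)]$ contains a solution.
  In particular, $G$ has a solution if and only if it has a $c$-draft.
\end{theorem}

\begin{proof}
  We get rid of the new edges one by one, while keeping the tails of
  the later ones hidden.  Put $Y_r=Y$.  For $i=r,\dots,1$, replace
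  $A_i$ and $B_i$ by subpaths that start at their tips and have cost
  exactly $|Y_i|+\lambda+1$.  Then obtain $Y_{i-1}$ by adding to $Y_i$
  a smallest set hiding $A_i$ and a smallest set hiding $B_i$.  We
  have $|Y_{i-1}|+\lambda+1\leq 3(|Y_i|+\lambda+1)$, and $r\leq 2k$,
  so the required subpaths exist.

  For $0\leq i\leq r$, let $H_i$ be the graph $G[F\cup\beta(Y_i)]$
  with the edges $e_{i+1},\dots,e_r$ added.  We prove by induction
  that $H_i$ contains a solution.  In $H_0$, the vertices of $F$
  induce one.  Let $i\geq 1$, and let $T$ be a minimal solution of
  $H_{i-1}$.  As $H_{i-1}-e_i$ is an induced subgraph of $H_i$, we may
  assume that $T$ uses $e_i$.  Since $Y_{i-1}$ hides $A_i\cup B_i$,
  the vertices of this set have degree~2 in $H_{i-1}$.  None of them
  is a terminal, so $T$ contains them all, along with their neighbors.
  Hence $T-e_i$ is a forest of $H_i$ with two components, and $A_i$
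  and $B_i$ are tails in different components.

  Let $X$ be a set of at most $\lambda$ vertices of $H_i$, and put
  $C=\beta(X\cup Y_i)$.  The set $X\cup Y_i$ is too small to hide
  $A_i$ or $B_i$.  So $C$ is a connected subgraph of $H_i$ that meets
  $N[A_i]$ and $N[B_i]$.  Since $Y_i$ hides the ends of $e_{i+1},\dots,
  e_r$, these edges have no end in $C$.  So $C$ avoids the closed
  neighborhood of $X$ in $H_i$, as it does in $G$.  By
  Theorem~\ref{th:join}, $H_i$ contains a solution.
\end{proof}

\section{Finding tripods}
\label{sec:tripod}

A \emph{tripod} is a tree of $G$ with exactly three leaves.  Its
\emph{legs} are the three paths left by deleting its vertex of
degree~3.  It is an \emph{$a$-tripod} if every leg has cost at least
$a$.  We look for tripods by cutting a Gy\'arf\'as path into three
pieces and running three-in-a-tree on them.  This idea is taken from
the work of Chudnovsky, Pilipczuk, Pilipczuk and
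Thomass\'e~\cite{CPPT} and of Majewski et al.~\cite{M} on graphs with
no long claws.

\begin{theorem}[Gy\'arf\'as \cite{Gy}, see \cite{M} for this form]
  \label{th:gyarfas}
  In any non-empty graph $H$, one can find in polynomial time a path
  $Q$ such that every component of $H\sm N[Q]$ has at most $|V(H)|/2$
  vertices.
\end{theorem}

\begin{lemma}
  \label{l:tripod}
  There is an algorithm that takes $G$ and a set $Y$ of size $O(\log
  n)$, runs in time $n^{O(\log n)}$, and outputs one of the following:
  \begin{itemize}
  \item a $c$-tripod in $\beta(Y)$ whose cost is at most $3c+1$;
  \item a set $Y'$ of size $O(\log n)$ and a positive integer
    $s=O(\log n)$ such that $\beta(Y')$ contains no $s$-tripod.
  \end{itemize}
\end{lemma}

\begin{proof}
  Put $s=9^k(|Y|+3c+\lambda+1)$.  If $\beta(Y)$ is empty, output
  $Y'=Y$.  Otherwise, let $Q$ be the path given by
  Theorem~\ref{th:gyarfas} in $\beta(Y)$.  If a set $X$ hides $Q$,
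  then $\beta(X\cup Y)$ is included in $\beta(Y)\sm N[Q]$, so it is
  empty.  Hence, if $\cost(Q)<3(c+s)+2$, we output $Y'=X\cup Y$ for a
  smallest such $X$.

  Otherwise, going along $Q$, we find consecutive subpaths
  \[
  R_1,\ A_1,\ \{x_1\},\ R_2,\ A_2,\ \{x_2\},\ R_3,\ A_3
  \]
  with $\cost(R_i)=c$ and $\cost(A_i)=s$.  The three paths $R_i\cup
  A_i$ are pairwise anticomplete.  Let $F$ be their union, and let
  $z_i$ be the first vertex of $R_i$.  Add at most $3c$ vertices to
  $Y$ to get a set $Y_1$ that hides every $R_i$.  Add at most $3s$
  more to get a set $Y'$ that hides $F$.

  Apply Theorem~\ref{th:three} to $z_1,z_2,z_3$ in $H=G[F\cup
  \beta(Y_1)]$.  Note that $H$ is included in $\beta(Y)$.  In $H$, the
  vertex $z_i$ has degree~1 and the other vertices of $R_i$ have
  degree~2.  So if a tree is found, its smallest subtree containing
  $z_1,z_2,z_3$ is a tripod whose legs include $R_1$, $R_2$ and $R_3$.
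  We shorten each leg until its cost is exactly $c$, and output the
  result.

  If no tree is found, we output $Y'$.  Suppose that $\beta(Y')$
  contains an $s$-tripod $S$.  Then $S$ is anticomplete to $F$.
  Pairing the legs of $S$ with $A_1$, $A_2$ and $A_3$ makes $F\cup S$
  an $s$-draft for the terminals $z_1,z_2,z_3$.  Since $S\subseteq
  \beta(Y_1)$ and $s\geq 9^k(|Y_1|+\lambda+1)$, Theorem~\ref{th:draft}
  gives a tree of $H$ through $z_1,z_2,z_3$, a contradiction.
\end{proof}

\section{Uncovering part of a solution}
\label{sec:uncover}

This section contains the recursive calls.  By the \emph{oracle} we
mean an algorithm that finds a solution, when there is one, in any
instance with at most $k$ terminals and at most $2n/3$ vertices.  We
assume that $n$ is larger than a suitable constant.

\begin{lemma}
  \label{l:uncover}
  There is an algorithm that takes $G$, a set $X_0\supseteq Z$ of size
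  $O(\log n)$ and a positive integer $h=O(\log n)$, and outputs a list
  of forests of $G$, using $n^{O(\log^3 n)}$ steps and oracle calls.
  If $G$ has a light solution, then for some forest $K$ in the list,
  there are a minimal solution $T$ and a set $X\supseteq X_0$ such
  that:
  \begin{itemize}
  \item $K=T\sm\beta(X)$;
  \item every path of $T$ from $N[X_0]$ to $\beta(X)$ has cost greater
    than $h$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Let $T^*$ be a light solution.  We describe the run in which all
  guesses are correct.  Any run that exceeds the size bounds obtained
  below, or that fails to produce a forest, is abandoned.

  Put $t=6k^2h+1$.  There are rounds $0,\dots,t$, and round $i$ uses a
  set $X_i$, where $X_0\subseteq X_1\subseteq\dots\subseteq X_t$.  We
  maintain a minimal solution $T$, initially $T^*$, which the
  algorithm knows only in part.  Its value at the end of round $i$ is
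  $T_i$.  Put $\beta_{-1}=V(G)$ and
  \[
  \beta_i=\beta(X_i),\qquad \Pi_i=T^*\cap N[X_i],\qquad
  \Lambda_i=T^*\cap N[\Pi_i].
  \]
  At the start of round $i$, we guess the new elements of $X_i$,
  $\Pi_i$ and $\Lambda_i$.

  The \emph{cells} of round $i$ are the components of $G\sm N[X_i]$,
  other than $\beta_i$, that are included in $\beta_{i-1}$.  A cell
  has at most $n/2$ vertices.  It avoids $N[X_0]$, so it contains no
  terminal.  The cells of all rounds are pairwise anticomplete, and
  every vertex of $G$ is in a cell, in $N[X_t]$ or in $\beta_t$.

  During round $i$, as long as $T$ meets an untreated cell $D$ of this
  round, we guess such a cell and \emph{treat} it.  This replaces $T$
  by a minimal solution $T'$ such that:
  \begin{itemize}
  \item[(a)] $T'\sm D\subseteq T$;
  \item[(b)] every edge of $T'$ with exactly one end in $D$ is an edge
    of $T$, and its end in $D$ belongs to $\Lambda_i$.
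  \end{itemize}
  By~(a), the vertices of $T$ outside the treated cells always belong
  to $T^*$.  In particular, $T\cap N[D]\subseteq T^*$ when we come to
  treat $D$.

  Here is how to treat $D$.  Put $\ell_D=|D\cap\Lambda_i|$.  Guess
  $D\cap\Lambda_i\cap T$, and put
  \[
  D'=(D\sm N[\Pi_i])\cup(D\cap\Lambda_i\cap T).
  \]
  Then $T\cap D\subseteq D'$.  Consider an edge between $D'$ and $T\sm
  D$.  Its end outside $D$ is in $T^*\cap N[X_i]=\Pi_i$, so its other
  end is in $\Lambda_i\cap T$.  Thus it is an edge of $T$, and there
  are at most $k\ell_D$ such edges.  There is at least one, so
  $\ell_D\geq 1$.  It follows that every minimal solution $T'$ of
  $G_D=G[D'\cup T]$ satisfies (a) and~(b).

  The vertices of $T\sm D$ that are not nodes of $T$ and have no
  neighbor in $D'$ have degree~2 in $G_D$.  Contract each maximal path
  of such vertices to a single vertex.  The resulting graph consists
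  of $G[D']$, a forest on $O(\ell_D)$ vertices that contains the
  terminals, and $O(\ell_D)$ edges between the two.  We guess this
  forest, its terminals and these edges, and call the oracle.  There
  is a solution, because $T$ yields one.  Make the returned solution
  minimal and undo the contractions.  This gives a minimal solution
  $T'$ of $G_D$, of which the algorithm knows the forest $F_D=T'\cap
  D$.

  We still have to define $X_{i+1}$.  An \emph{exit} of round $i$ is a
  vertex $u\in\beta_i$ such that some path of $T_i$ from $N[X_0]$ to
  $u$ has no other vertex in $\beta_i$.  Exits belong to $T^*$.  Since
  $T^*$ is light, $T_i$ has at most $6k|X_0|$ vertices in $N[X_0]$.
  Each of them leads to at most $k$ exits, because $T_i$ has at most
  $k$ leaves.  For an exit $u$, let $J(u)$ be the union of all paths
  of $T^*$ that start at $u$ and have cost at most $h$.  It is the
  union of at most $k$ of them, so $\cost(J(u))\leq kh$.  We obtain
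  $X_{i+1}$ by adding to $X_i$, for each exit $u$, a smallest set that
  hides $J(u)$.

  Each round adds $O(\log^2n)$ vertices, so $|X_t|=O(\log^3n)$.  As
  $T^*$ is light, $\Pi_t$ and $\Lambda_t$ also have size $O(\log^3n)$.
  The cells are disjoint, so the numbers $\ell_D$ sum to at most
  $|\Lambda_t|$.  Hence the guesses amount to $O(\log^3n)$ vertices or
  integers at most $n$.  Also, each graph given to the oracle has at
  most $n/2+O(\log^3n)\leq 2n/3$ vertices.  We now show that the lemma
  holds with $T=T_t$ and $X=X_t$.

  \begin{claim}
    Every path $R$ of $T_t$ from $N[X_0]$ to $\beta_t$ has cost
    greater than $h$.
  \end{claim}

  \begin{proofclaim}
    For $0\leq i\leq t$, let $u_i$ be the first vertex of $R$ in
    $\beta_i$, and let $R_i$ be the part of $R$ up to $u_i$.  It has
    at least one edge.  We have $R_t\subseteq T_t$.  Suppose that
    $R_i\subseteq T_i$ with $i\geq 1$, so that $R_{i-1}\subseteq T_i$.
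    Only the last vertex of $R_{i-1}$ can be in a cell of round $i$.
    Undoing the treatments of this round one by one, we see from (a)
    and (b) that $R_{i-1}\subseteq T_{i-1}$.  So for every $i$, the
    vertex $u_i$ is an exit of round $i$.

    If $i<j$, then $u_j\in\beta_{i+1}$, so $u_j\notin J(u_i)$.  Thus
    $u_iT^*u_j$ has cost greater than $h$.  Suppose that a set $Y$ of
    size at most $h$ hides $R$, and put $S=N(\beta(Y))\subseteq N[Y]$.
    Each path $u_iT^*u_j$ meets $N[\beta(Y)]$ while its ends do not,
    so it meets $S$.  Hence $u_0,\dots,u_t$ are in $t+1$ different
    components of $T^*\sm S$.  But $|T^*\cap S|\leq 6kh$ and $T^*$ has
    maximum degree at most $k$.  So there are at most $t$ components,
    a contradiction.
  \end{proofclaim}

  \begin{claim}
    The forest $K=T_t\sm\beta_t$ can be recovered with $O(\log^3n)$
    further guesses.
  \end{claim}

  \begin{proofclaim}
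    Untreated cells are disjoint from $T_t$.  So the vertices of $K$
    outside the treated cells form a subset of $\Pi_t$, which we
    guess.  Let $D$ be a treated cell.  No vertex of $N[D]$ is added
    to $T$ after $D$ is treated.  In particular $K\cap D\subseteq
    F_D$.  A vertex of degree at most~1 in $K\cap D$ is not a
    terminal, so it has a neighbor in $T_t\sm D$.  By~(b), it belongs
    to $\Lambda_t$.  Hence each component $C$ of $K\cap D$ is the
    smallest subtree of $F_D$ that contains $C\cap\Lambda_t$.  The
    sets $C\cap\Lambda_t$ are disjoint subsets of $\Lambda_t$, and we
    guess them.
  \end{proofclaim}

  The output is the list of the forests $K$ produced by all runs.
\end{proof}

\section{The main theorem}
\label{sec:main}

\begin{lemma}
  \label{l:finddraft}
  If $G$ has a light solution, then a $c$-draft can be found with
  $n^{O(\log^3n)}$ steps and oracle calls.
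\end{lemma}

\begin{proof}
  We can test whether an object is a $c$-draft in time $n^{O(\log
    n)}$.  So again it is enough to describe the run with correct
  guesses.

  \medskip
  \noindent{\bf Step 1:} we find a forest $F$ of cost $O(\log n)$ that
  contains $Z$, has at most $k$ components, and has a tail of cost at
  least $c$ in each of them.

  Put $\rho_j=jc+1$ for $0\leq j\leq k$.  Apply Lemma~\ref{l:uncover}
  with $X_0=Z$ and $h=\rho_k$, and guess $K$ in the list.  Let $T$ be
  the corresponding solution.  Let $F_j$ be the union of the paths of
  $T$ that start at a terminal and have cost at most $\rho_j$.  All
  these paths lie in $K$, so we can compute $F_j$.  Each component of
  $F_j$ contains a terminal.  So the number of components is between 1
  and $k$, and does not increase with $j$.  Choose $j<k$ such that
  $F_j$ and $F_{j+1}$ have the same number $q$ of components.  Then
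  each component of $F_{j+1}$ includes exactly one component of $F_j$.
  If $q=1$, then $F_j$ is a solution and we stop.

  Otherwise, let $C$ be a component of $F_j$, and follow a path of $T$
  from $C$ to a terminal outside $C$.  Let $y$ be its last vertex in
  $C$, let $w$ be its first vertex outside $F_{j+1}$, and let $A_C$ be
  the interior of $yTw$.  For some terminal $z$ we have $\cost(zTy)
  \leq\rho_j$, whereas $\cost(zTw)\geq\rho_{j+1}+1$.  Hence
  $\cost(A_C)\geq c$.  We guess the ends of the paths $A_C$ in $K$,
  and let $F$ be the union of $F_j$ and these paths.  It has $q$
  components, and each $A_C$ is a tail of $F$.  Since $F_{j+1}$ is a
  union of at most $k^2$ paths of cost at most $h$, we have
  $\cost(F)\leq k^2h$.

  \medskip
  \noindent{\bf Step 2:} we try to add $q-2$ tripods to $F$.

  Repeat the following $q-2$ times.  Compute a smallest set $Y$ that
  hides $F$, and apply Lemma~\ref{l:tripod}.  If it returns a set $Y'$
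  and an integer $s$, go to Step~3.  Otherwise it returns a $c$-tripod
  anticomplete to $F$, which we add to $F$.  The cost of $F$ remains
  $O(\log n)$.

  If we never go to Step~3, we end with $q$ components that have one
  tail each and $q-2$ tripods that have three tails each.  All these
  tails have cost at least $c$.  Take any tree with $q$ leaves and
  $q-2$ other vertices, all of degree~3, and pair the tails along its
  $2q-3$ edges.  This is a $c$-draft.

  \medskip
  \noindent{\bf Step 3:} we know that $\beta(Y')$ contains no
  $s$-tripod, and we start afresh.

  Apply Lemma~\ref{l:uncover} with $X_0=Y'\cup Z$ and $h=s+c+2$, and
  guess $K$ in the new list.  Let $T$ and $X$ be as in that lemma.

  \begin{claim}
    If $b$ is a node of $T$ and $w\in T\cap\beta(X)$, then
    $\cost(bTw)\geq c+2$.
  \end{claim}

  \begin{proofclaim}
    We have $w\in\beta(X_0)$.  So if $b\notin\beta(X_0)$, then $bTw$
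    meets $N[X_0]$ and has cost greater than $h$.  Suppose that
    $b\in\beta(X_0)$.  Then $b$ is not a terminal, so it has degree at
    least~3 in $T$.  Follow three paths of $T$ from $b$ to terminals,
    through three different neighbors of $b$, and stop each at its
    first vertex in $N[X_0]$.  Their interiors lie in $\beta(X_0)
    \subseteq\beta(Y')$.  As there is no $s$-tripod there, one of
    these interiors has cost less than $s$.  So $\cost(pTb)\leq s+1$
    for some $p\in T\cap N[X_0]$.  On the other hand, $\cost(pTw)\geq
    h+1=s+c+3$, and $pTw\subseteq pTb\cup bTw$.
  \end{proofclaim}

  In particular, no node of $T$ is in $\beta(X)$.  From each segment
  of $T$ that meets $\beta(X)$, delete the subpath from its first to
  its last vertex in $\beta(X)$.  This leaves a forest included in
  $K$.  By the claim, the two remaining parts of such a segment have
  cost at least $c$.  They are tails, and we pair them with each
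  other.  The result is a $c$-draft.  Its forest has at most $5k$
  leaves, and each of its components is the smallest subtree of $K$
  that contains the leaves of this component.  So we find the draft by
  guessing a bounded number of vertices.
\end{proof}

\begin{theorem}
  \label{th:main}
  Let $k$ be fixed.  There is a deterministic algorithm that takes a
  graph on $n$ vertices and at most $k$ terminals, runs in time
  $n^{O(\log^4n)}$, and either outputs an induced tree that contains
  all the terminals or correctly reports that there is none.
\end{theorem}

\begin{proof}
  Graphs whose size is bounded by a constant are handled by brute
  force.  For larger graphs, recursive calls play the role of the
  oracle.

  To decide whether a solution exists, run the algorithm of
  Lemma~\ref{l:finddraft} on each graph listed by Lemma~\ref{l:clean},
  with $n$, $c$ and all costs taken in that graph.  Answer yes if a
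  $c$-draft is found and verified in one of them.  By
  Theorem~\ref{th:draft}, this answer is correct.  Conversely, if
  there is a solution, then by Lemma~\ref{l:clean} a smallest one is
  light in one of the listed graphs.  So a $c$-draft is found.

  To find a solution, consider the non-terminal vertices in turn, and
  delete each one whose removal leaves a positive instance.  At the
  end, every remaining vertex is in every solution, so the remaining
  graph is itself a solution.

  Let $\tau(n)$ be the running time on graphs with at most $n$
  vertices.  Then
  \[
  \tau(n)\leq n^{O(\log^3n)}\,\tau(\lfloor 2n/3\rfloor).
  \]
  The recursion has depth $O(\log n)$, so $\tau(n)=n^{O(\log^4n)}$.
\end{proof}

The logarithms in the exponent have two sources: the random coloring
in Theorem~\ref{th:join} and the depth of the recursion.  A positive
answer to the first question below would remove the former, and give
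running time $n^{O(\log n)}$ with the same proof.

\begin{question}
  In Theorem~\ref{th:join}, can $\gamma\log n$ be replaced by a
  function of $k$ alone?
\end{question}

\begin{question}
  Can $k$-in-a-tree be solved in polynomial time for every fixed $k$?
\end{question}

\end{document}
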